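\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,esint}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hdim}{H.dim}
\newcommand{\D}{\mathbb D}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\Hh}{\mathbb H^3}

\begin{document}
\title{McMullen's identity as a global inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
McMullen's identity relates the Hausdorff dimension of a dynamical quasicircle to the asymptotic variance of its Riemann map, to second order near a round circle. We show that for quasi-Fuchsian groups, one half of the identity holds with no error term: the dimension of the limit set is at least $1+(\sigma_+^2+\sigma_-^2)/8$, where $\sigma_\pm^2$ are the variances seen from the two sides. The constant is sharp in every genus. For general Jordan repellers, we show that the inequality fails with any constant. The proof compares volumes in the quotient 3-manifold by counting critical points.
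\end{abstract}
\maketitle

\section{Introduction}

Let $f$ be a conformal map of the unit disk $\D$. Since the work of Makarov \cite{Mak}, it has been understood that $\log f'$ fluctuates near the unit circle much like a Gaussian. The size of the fluctuations can be measured by the constant $C_{\mathrm{LIL}}$ in the law of the iterated logarithm, or by the following quantities:
\begin{itemize}
\item The \emph{asymptotic variance}
$$\sigma^2(\log f')=\limsup_{r\to1}\frac1{|\log(1-r)|}\fint_{|z|=r}|\log f'|^2\,|dz|.$$
\item The \emph{integral means spectrum}
$$\beta(t)=\limsup_{r\to1}\frac1{|\log(1-r)|}\log\fint_{|z|=r}|f'|^t\,|dz|.$$
\end{itemize}
If $\partial f(\D)$ is a Jordan curve invariant under a hyperbolic conformal dynamical system, then
\begin{equation}\label{eq:principle}
\sigma^2=C_{\mathrm{LIL}}^2=2\beta''(0).
\end{equation}
We refer to Ivrii \cite[Theorem 1.1]{Iv} for a martingale proof and the history.

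The dimension $\delta$ of such a curve solves $\beta(\delta)=\delta-1$. The Gaussian approximation $\beta(t)\approx\sigma^2t^2/4$ therefore suggests that
\begin{equation}\label{eq:mcm}
\delta\approx1+\sigma^2/4.
\end{equation}
McMullen \cite{Mc} proved (\ref{eq:mcm}) to second order along paths of dynamical systems that start at a round circle. This is the link between variance and dimension that motivates \cite{AIPP,Iv}. However, (\ref{eq:principle}) concerns $t=0$, while the dimension is read off at $t\ge1$. It is natural to ask what remains of (\ref{eq:mcm}) for one fixed curve, far from a circle. The answer depends on the kind of dynamics.

By a \emph{quasi-Fuchsian group} we mean a quasiconformal conjugate $\Gamma$ of a cocompact torsion-free Fuchsian group. Its limit set $\Lambda$ splits the sphere into two domains $\Omega_\pm$, with Riemann maps $f_\pm:\D\to\Omega_\pm$. We write $\delta=\Hdim\Lambda$ and $\sigma_\pm^2=\sigma^2(\log f_\pm')$. Each variance is computed in a M\"obius coordinate in which the corresponding domain is bounded.

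\begin{theorem}\label{main}
For every quasi-Fuchsian group,
$$\delta\ \ge\ 1+\frac{\sigma_+^2+\sigma_-^2}{8},$$
with equality only for Fuchsian groups. The constant $1/8$ is sharp: along any path in a Bers slice that leaves the Fuchsian locus with non-zero speed, $8(\delta-1)/(\sigma_+^2+\sigma_-^2)\to1$ at the initial point.
\end{theorem}

There is no smallness assumption, and no dependence on the genus or on the injectivity radius. Let $A$ denote the hyperbolic area of each of the surfaces $X_\pm=\Omega_\pm/\Gamma$. Let $\|\phi_\pm\|^2=\int|S_{f_\pm}|^2\rho_\D^{-2}$, integrated over a fundamental domain, be the squared Weil--Petersson norm of the Schwarzian derivative.

\begin{corollary}\label{cor}
For every quasi-Fuchsian group,
$$\delta\ge1+\frac{\|\phi_+\|^2+\|\phi_-\|^2}{3A}\qquad\text{and}\qquad C^2_{\mathrm{LIL}}(\log f'_\pm)\le8(\delta-1).$$
The constant in the first inequality is sharp.
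\end{corollary}

The equalities (\ref{eq:principle}) and McMullen's identity hold for Julia sets just as they do for limit sets. Theorem \ref{main} does not:

\begin{theorem}\label{repeller}
There is a constant $c>0$ with the following property. For any $\eta>0$, there is a hyperbolic polynomial-like map whose Julia set is a quasicircle of dimension less than $1+\eta$, while the Riemann map $\Phi$ onto its interior satisfies $\sigma^2(\log\Phi')\ge c$.
\end{theorem}

Theorem \ref{main} is a sharp quantitative form of Bowen's theorem \cite{Bo} that $\delta>1$ off the Fuchsian locus. The second-order behaviour of $\delta$ at that locus is due to Bridgeman and Taylor \cite{BT} and McMullen \cite{Mc}. Among global estimates, Canary \cite{Ca} showed that $\delta$ is close to $2$ when the convex core is large compared with its boundary. Sanders \cite{Sa} bounded $\delta$ from below by the curvature of a minimal surface. To our knowledge, no earlier global bound has McMullen's constant or involves the asymptotic variance.

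As in \cite{Ca}, we use a test function for the Laplacian of $M=\Hh/\Gamma$. To obtain the sharp constant, we build it from Epstein's surfaces \cite{Ep} rather than from the convex core. These surfaces may fold over themselves, so their area formula only gives a signed volume. To deal with the folds, we borrow the count of maxima and saddles behind the recent proof of Brennan's conjecture by OpenAI \cite{OAI}, in the form given by Binder, Ivrii, Prause and Smirnov \cite{BIPS}; see also Hedenmalm \cite{He}. In those papers the count yields universal upper bounds. Here a M\"obius-invariant version of it yields a lower bound for $\delta$ in terms of the Schwarzians and the renormalized volume $V_R$ (Lemma \ref{rayleigh}). We then pass from $V_R$ to the variance through the Grunsky operator, adapting a computation of Takhtajan and Teo \cite{TT2}.

\begin{remark}
We do not determine the universal constants $\Sigma^2$ and $\Sigma^2(k)$ of \cite{Iv}, which remain the main open problem in this area. We also do not know whether the one-sided inequality $\delta\ge1+\sigma_+^2/4$ holds.
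\end{remark}

\subsection*{Notation}
We write $\Omega=\Omega_+\cup\Omega_-$, and $\rho$ for the density of the hyperbolic metric of curvature $-1$. The symbol $\fint$ denotes an average. The letter $C$ stands for absolute constants.

\section{The variance of a quasi-Fuchsian group}\label{sec:var}

In this section, we express the asymptotic variance through Grunsky coefficients. We work on one side and drop the subscript $\pm$.

\subsection{Grunsky coefficients}
For $\gamma\in\Aut\D$, put $F=f\circ\gamma$ and expand
\begin{equation}\label{eq:bk}
\frac{F'(0)}{F(\zeta)-F(0)}=\frac1\zeta+b_0(\gamma)+h(\gamma,\zeta),\qquad h(\gamma,\zeta)=\sum_{k\ge1}b_k(\gamma)\zeta^k.
\end{equation}
Composing $f$ on the left with a M\"obius map only changes $b_0$. Hence $h$ and the $b_k$, $k\ge1$, descend to the compact space $\Gamma_0\backslash\Aut\D$, where $\Gamma_0=f^{-1}\Gamma f$. The modulus $|b_k|$ depends only on the point $F(0)\in\Omega/\Gamma$.

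Let $\E$ denote the average with respect to Haar measure. Set
$$B_k=\E|b_k|^2,\qquad q=B_1,\qquad m=\sum_{k\ge1}kB_k.$$
By the area theorem, $m<1$. Since $S_F(0)=-6b_1$, we have
\begin{equation}\label{eq:wp}
\|\phi\|^2=\tfrac94Aq.
\end{equation}

\begin{lemma}\label{varformula}
We have $\sigma^2(\log f')=4\sum_{k\ge1}B_k$.
\end{lemma}

\begin{proof}
For $z=re^{i\theta}$, let $\gamma_z(\zeta)=e^{i\theta}(\zeta+r)/(1+r\zeta)$. Then $\gamma_z(-r)=0$ and
$$b_0(\gamma_z)=r-\tfrac12e^{i\theta}(1-r^2)\frac{f''}{f'}(z).$$
Evaluate (\ref{eq:bk}) at $\zeta=-r$. As $f(\D)$ is a bounded Jordan domain, $(1-r^2)f'(z)\to0$ uniformly as $r\to1$, and so does the left side of (\ref{eq:bk}). Furthermore, $h$ is continuous on the compact space $(\Gamma_0\backslash\Aut\D)\times\overline\D$. Therefore, uniformly in $\theta$,
$$\tfrac12e^{i\theta}(1-r^2)\frac{f''}{f'}(z)=h(\gamma_z,-1)+o(1).$$
Large circles equidistribute in $\Gamma_0\backslash\Aut\D$, see \cite{EM}. Using rotation invariance and Parseval's identity, we obtain
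$$\fint_{|z|=r}(1-r^2)^2\Bigl|\frac{f''}{f'}\Bigr|^2\ \longrightarrow\ 4\,\E|h(\gamma,-1)|^2=4\sum_{k\ge1}B_k.$$
It remains to integrate the identity $\Delta|\log f'|^2=4|f''/f'|^2$ twice in $r$.
\end{proof}

\subsection{Comparing the coefficients}
The following lemma uses the invariance of $\E$ under the whole group $\Aut\D$.

\begin{lemma}\label{coeff}
We have $m\ge3q$ and
$$\frac{3q}2\ \le\ \frac{\sigma^2}4\ \le\ \frac m3+\frac q2.$$
\end{lemma}

\begin{proof}
Consider the Grunsky kernel
$$K_F(\zeta,\omega)=\frac{F'(\zeta)F'(\omega)}{(F(\zeta)-F(\omega))^2}-\frac1{(\zeta-\omega)^2}.$$
Write $K_F(0,\zeta)=\sum_{k\ge1}c_k\zeta^{k-1}$ and $K_F(\zeta,\zeta)=\sum_{j\ge0}s_j\zeta^j$. Then $c_k=-kb_k$. By the symmetry of the kernel, $s_0=c_1$ and $s_1=2c_2$.

Let $\gamma_a(\zeta)=(\zeta+a)/(1+\bar a\zeta)$. For a function $u$ on $\Gamma_0\backslash\Aut\D$, let $Du$ and $\bar Du$ be the $\partial_a$ and $\partial_{\bar a}$ derivatives of $u(\gamma\circ\gamma_a)$ at $a=0$. Invariance of Haar measure gives
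$$\E\bigl[u\,\overline{Dv}\,\bigr]=-\E\bigl[\bar Du\cdot\bar v\bigr].$$
Since $K_{F\circ\gamma_a}(\zeta,\omega)=\gamma_a'(\zeta)\gamma_a'(\omega)K_F(\gamma_a\zeta,\gamma_a\omega)$ and $\gamma_a(\zeta)=\zeta+a-\bar a\zeta^2+O(|a|^2)$,
$$Ds_j=(j+1)s_{j+1},\qquad\bar Ds_{j+1}=-(j+4)s_j,\qquad\bar Dc_{k+1}=-(k+1)c_k.$$
Integrating by parts, we find
$$\E|s_{j+1}|^2=\frac{j+4}{j+1}\,\E|s_j|^2,\qquad\E[c_{k+1}\bar s_k]=\frac{k+1}k\,\E[c_k\bar s_{k-1}].$$
Thus $\E|s_{k-1}|^2=\binom{k+2}3q$ and $\E[c_k\bar s_{k-1}]=kq$. By the Cauchy--Schwarz inequality,
$$R_k:=B_k-q\Big/\binom{k+2}3\ \ge\ 0,$$
and $R_1=R_2=0$. Summing in $k$ and using Lemma \ref{varformula}, we get
$$\frac{\sigma^2}4=\frac{3q}2+\sum_{k\ge3}R_k,\qquad m=3q+\sum_{k\ge3}kR_k.$$
All three inequalities follow.
\end{proof}

\section{The Folding Lemma}

From now on, $q=(q_++q_-)/2$ and $m=(m_++m_-)/2$ denote averages over the two sides.

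\subsection{The Epstein map}
A point $p=(\xi,y)$ of the upper half-space $\Hh$ determines the visual metric $v_p(z)=2y/(|z-\xi|^2+y^2)$ on the sphere. Define
$$\ell_p(z)=\log\frac{v_p(z)}{\rho(z)}\quad(z\in\Omega),\qquad H(p)=\max_\Omega\ell_p.$$
These definitions are M\"obius-invariant. The function $\ell_p$ tends to $-\infty$ at $\Lambda$. It is strictly superharmonic, since $\Delta\ell_p=-v_p^2-\rho^2$.

For fixed $z$, the function $p\mapsto-\ell_p(z)$ is a Busemann function. So $H$ is a $1$-Lipschitz function on $M$. If $p$ is at distance $d>0$ from the convex hull of $\Lambda$, then comparison with the round disk cut off by a support plane shows that $H(p)\ge d$. Hence
$$V(t):=\vol\{p\in M:H(p)\le t\}<\infty.$$

\begin{lemma}\label{jacobian}
For $(z,t)\in\Omega\times\mathbb R$, there is a unique point $p=\mathcal E(z,t)$ such that $z$ is a critical point of $\ell_p$ and $\ell_p(z)=t$. The map $\mathcal E$ is smooth and equivariant. With respect to the hyperbolic measures, its Jacobian has absolute value $|J|$, where
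$$J(z,t)=\cosh^2t-\tfrac94|b_1(z)|^2e^{-2t}.$$
The Hessian determinant of $\ell_p$ at $z$ has the same sign as $J$.
\end{lemma}

\begin{proof}
The map $p\mapsto(\log v_p(z),\partial_{\bar z}\log v_p(z))$ is a diffeomorphism from $\Hh$ onto $\mathbb R\times\C$. This gives existence, uniqueness and smoothness.

After a M\"obius transformation, we may assume that $z=0$ and that its component of $\Omega$ is the image of a map $f$ with
\begin{equation}\label{eq:normal}
g(\zeta):=\frac1{f(\zeta)}=\frac1\zeta+\sum_{k\ge1}b_k\zeta^k.
\end{equation}
Then $\log\rho(w)=\log2+|w|^2+3\re(b_1w^2)+O(|w|^3)$. Therefore $p=(0,y)$ with $y=e^{-t}$, and
$$\ell_p(w)=t-(1+y^{-2})|w|^2-3\re(b_1w^2)+O(|w|^3).$$
The Hessian determinant is a positive multiple of $(1+y^2)^2-9|b_1|^2y^4$.

The critical point equation shows that the horizontal coordinate of $\mathcal E(w,t)$ is
$$\xi=w+y^2(w+3\bar b_1\bar w)+O(|w|^2).$$
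The curve $t\mapsto\mathcal E(0,t)$ is vertical and has unit speed. As $\rho(0)=2$, the Jacobian is $\bigl((1+y^2)^2-9|b_1|^2y^4\bigr)/(4y^2)=J$, up to sign.
\end{proof}

Above a universal height, there are no folds.

\begin{lemma}\label{unique}
Let $t_0=\frac12\log3$. If $z$ is a critical point of $\ell_p$ with $\ell_p(z)\ge t_0$, then $\ell_p(w)<\ell_p(z)$ for all other $w\in\Omega$.
\end{lemma}

\begin{proof}
Use the normalization (\ref{eq:normal}), so that $p=(0,y)$ with $y^2\le1/3$. Let $s=|\zeta|^2\in(0,1)$. The area theorem and the Cauchy--Schwarz inequality give
$$|g'(\zeta)|\le\frac1{s(1-s)},\qquad|\zeta g(\zeta)-1|\le\frac s{\sqrt{1-s}}.$$
By the first bound,
$$e^{\ell_p(f(\zeta))-\ell_p(0)}=\frac{y^2(1-s)|g'|}{1+y^2|g|^2}\le\frac{y^2}{s+y^2|\zeta g|^2}.$$
If $s>y^2$, this is less than $1$. If $s\le y^2$, the second bound gives $|\zeta g|^2\ge1-\sqrt6\,s>1-3s$, and the conclusion is the same.

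The values omitted by $g$ lie in $\{|w|\le2\}$. Hence the other component of $\Omega$ lies in the disk $\{|w|>1/2\}\cup\{\infty\}$. Comparing hyperbolic metrics, we see that $e^{\ell_p}\le2y<1/y=e^{\ell_p(0)}$ on that component.
\end{proof}

\subsection{Comparing volumes}
By Lemma \ref{unique}, for $t>t_0$ the level set $\{H=t\}$ is the embedded Epstein surface $\mathcal E(\Omega\times\{t\})/\Gamma$. Its area is $V'(t)$, and the integral of its mean curvature is $V''(t)/2$. The \emph{renormalized volume} \cite{KS,BBB} is the number
\begin{equation}\label{eq:VR}
V_R=V(t)-\tfrac14V''(t)-At\qquad(t\text{ large}).
\end{equation}
It vanishes for Fuchsian groups. Put
$$W(t)=t+\tfrac12\sinh2t+\tfrac94qe^{-2t}.$$

\begin{lemma}[Folding Lemma]\label{folding}
For all $t\in\mathbb R$, we have $V(t)\ge V_R+AW(t)$. Equality holds for $t\ge t_0$.
\end{lemma}

\begin{proof}
Fix $t$. For almost every $p$, all critical points of $\ell_p$ are non-degenerate, by Sard's theorem, and $t$ is a regular value of $\ell_p$. Let $N(p,t)$ be the number of components of $\{\ell_p>t\}$.

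Each component is a smoothly bounded Jordan domain. Indeed, $\Omega_\pm$ are simply connected, so a hole would violate the minimum principle. By the Poincar\'e--Hopf theorem, $N(p,t)$ equals the number of maxima minus the number of saddles above level $t$. In view of Lemma \ref{jacobian},
$$N(p,t)=\sum_{\mathcal E(z,u)=p,\ u>t}\operatorname{sgn}J(z,u).$$
Clearly $N(p,t)\ge\chi_{\{H>t\}}(p)$. By Lemma \ref{unique}, equality holds if $t\ge t_0$.

Take $T>\max(t,t_0)$ and apply the area formula to $\mathcal E:(\Omega/\Gamma)\times(t,T)\to M$. The integral of $J(\cdot,u)$ over $\Omega/\Gamma$ is $AW'(u)$, so
$$A\bigl(W(T)-W(t)\bigr)=\int_M\bigl(N(p,t)-N(p,T)\bigr)\,d\vol\ \ge\ V(T)-V(t),$$
with equality if $t\ge t_0$. Thus $V-AW$ is constant on $[t_0,\infty)$, and is nowhere smaller than this constant. Since $W-W''/4=t$, the constant is $V_R$ by (\ref{eq:VR}).
\end{proof}

\section{Renormalized volume and the Grunsky operator}

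In this section, we bound $V_R$ from below by the quantities of Section \ref{sec:var}.

\begin{lemma}\label{grunsky}
We have $\displaystyle V_R\ge\frac{3A}4\log\frac1{1-m}$.
\end{lemma}

We use the variational formula for the renormalized volume \cite{TT1,KS}, normalized as in \cite{BBB}. If $\Gamma$ is deformed in the direction of an invariant Beltrami coefficient $\nu$ supported on $\Omega_-$, then
\begin{equation}\label{eq:variation}
\dot V_R=-\re\int_{\Omega_-/\Gamma}\nu\,S_\psi\,|dz|^2,\qquad\psi=f_-^{-1}.
\end{equation}
The computation below is an equivariant version of the one in \cite{TT2} for Weil--Petersson curves.

\subsection{A unitary matrix}
Place $\infty$ on $\Lambda$. Let $\mathcal A_\pm$ be the Bergman spaces of $\Omega_\pm$, viewed as spaces of holomorphic $1$-forms, and let $\bar{\mathcal A}_\pm$ be their conjugates. The Beurling transform $\mathcal S$, with kernel $-\pi^{-1}(z-w)^{-2}$, is a unitary map from $(0,1)$-forms to $(1,0)$-forms that commutes with $\Gamma$.

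The orthogonal complements of $\bar{\mathcal A}_\pm$ and $\mathcal A_\pm$ in $L^2(\Omega_\pm)$ are the closures of $\bar\partial C_c^\infty(\Omega_\pm)$ and $\partial C_c^\infty(\Omega_\pm)$. Since $\mathcal S\bar\partial=\partial$ and $\Lambda$ has zero area, $\mathcal S$ restricts to a unitary operator
$$\begin{pmatrix}G_+&T'\\T&G_-\end{pmatrix}:\ \bar{\mathcal A}_+\oplus\bar{\mathcal A}_-\to\mathcal A_+\oplus\mathcal A_-.$$
In particular,
\begin{equation}\label{eq:unitary}
1-G_+G_+^*=T'T'^*,\qquad1-G_-^*G_-=T'^*T',\qquad TG_+^*=-G_-T'^*.
\end{equation}

It is classical \cite{BeSc} that, pulled back to the disk, $G_\pm$ is the Grunsky operator, with kernel $-\pi^{-1}K_{f_\pm}$. On $\Omega_-$, the kernel of $G_-$ thus equals $S_\psi/(6\pi)$ on the diagonal. As $\Lambda$ is a quasicircle, $\|G_\pm\|<1$, see \cite[Section 9.4]{Po}. So $T'$ is invertible by (\ref{eq:unitary}).

For a bounded operator that commutes with $\Gamma$ and acts on one of the four spaces above, let $\tau$ be the integral of the diagonal of its kernel over a fundamental domain. This is the von Neumann trace \cite{At}. It is positive, and $\tau(B_1B_2)=\tau(B_2B_1)$ for equivariant maps between any two of the spaces. The Bergman kernel equals $\rho^2/(4\pi)$ on the diagonal, and $\int_\D|K_F(0,\zeta)|^2|d\zeta|^2=\pi\sum k|b_k|^2$. Hence
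\begin{equation}\label{eq:traces}
\tau(1)=\frac A{4\pi},\qquad\tau(G_\pm G_\pm^*)=\frac A{4\pi}\,m_\pm.
\end{equation}

\subsection{Proof of Lemma \ref{grunsky}}
Let $L=-\tau\log(1-G_+G_+^*)$. We claim that $V_R=3\pi L$.

Deform $\Gamma$ by quasiconformal maps $w^{s\nu}$, with $\nu$ as in (\ref{eq:variation}). Then $f_+$ is replaced by $w^{s\nu}\circ f_+$. Its Grunsky operator is bounded and has a kernel holomorphic in $s$, so it is holomorphic in norm. The first variation of $w^{s\nu}$ is the Cauchy transform of $\nu$, up to a quadratic polynomial. Therefore, for $z,z'\in\Omega_+$ and $w=w^{s\nu}$,
$$\frac d{ds}\bigg|_{s=0}\frac{w'(z)w'(z')}{(w(z)-w(z'))^2}=-\frac1\pi\int_{\Omega_-}\frac{\nu(\xi)\,|d\xi|^2}{(\xi-z)^2(\xi-z')^2}.$$
In other words, $\dot G_+=T'\bar P\nu T$, where $\bar P$ is the orthogonal projection onto $\bar{\mathcal A}_-$. Using (\ref{eq:unitary}) and the trace property,
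\begin{align*}
\dot L&=2\re\tau\bigl((1-G_+G_+^*)^{-1}\dot G_+G_+^*\bigr)=-2\re\tau\bigl((T'^*)^{-1}\bar P\nu G_-T'^*\bigr)\\
&=-2\re\tau(\bar P\nu G_-)=-\frac1{3\pi}\re\int_{\Omega_-/\Gamma}\nu\,S_\psi\,|dz|^2.
\end{align*}
By (\ref{eq:variation}), $V_R-3\pi L$ is constant on the Bers slice in which $X_+$ is fixed. Both terms vanish at its Fuchsian point, which proves the claim.

Now apply Jensen's inequality to the spectral measure of $G_+G_+^*$. With (\ref{eq:traces}), it gives $V_R\ge\frac34A\log\frac1{1-m_+}$. The same holds for $m_-$, and hence for $m$ by convexity. \qed

\section{Applications to Hausdorff dimension}

\subsection{A test function}
By Sullivan's theorem \cite{Su}, the bottom of the $L^2$ spectrum of $M$ is $\delta(2-\delta)$. Here $\delta\ge1$ because $\Lambda$ is a curve. Let
$$I_s=\int_0^\infty\frac{dt}{\cosh^{2s}t},\qquad\text{so that}\quad I_1=1,\quad I_2=\frac23,\quad I_{s+1}=\frac{2s}{2s+1}I_s.$$

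\begin{lemma}\label{rayleigh}
If $1<s\le2$ and $s\ge\delta$, then
$$2(s-1)I_s\ \ge\ (2-s)\frac{V_R}A+\frac94\,s\,(2I_{s+1}-1)\,q.$$
\end{lemma}

\begin{proof}
Let $U(t)=1$ for $t\le0$ and $U(t)=\cosh^{-s}t$ for $t\ge0$. Since $V(t)=O(e^{2t})$, the function $u=U\circ H$ belongs to $W^{1,2}(M)$. Put $\lambda=s(2-s)\le\delta(2-\delta)$ and $\Psi=(U')^2-\lambda U^2$. As $H$ is $1$-Lipschitz,
\begin{equation}\label{eq:ray}
0\le\int_M\bigl(|\nabla u|^2-\lambda u^2\bigr)\le\int_M\Psi(H)=-\int_0^\infty\Psi'(t)V(t)\,dt.
\end{equation}
For $t\ge0$,
\begin{align*}
\Psi(t)&=2s(s-1)\cosh^{-2s}t-s^2\cosh^{-2s-2}t,\\
\Psi'(t)&=2s^2\tanh t\,\cosh^{-2s}t\,\bigl(3-s-(1+s)\tanh^2t\bigr).
\end{align*}
Since $\tanh t_0=1/2$, we have $\Psi'\ge0$ on $[0,t_0]$. This covers the range in which the Folding Lemma can be a strict inequality. We may therefore replace $V$ by $V_R+AW$ in (\ref{eq:ray}).

The recursion for $I_s$ and direct integration give
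\begin{gather*}
\int_0^\infty\Psi\cosh^2t\,dt=s(s-1)I_s,\qquad\int_0^\infty\Psi\sinh2t\,dt=s,\\
\int_0^\infty\Psi\,dt=2s(s-1)I_s-s^2I_{s+1}.
\end{gather*}
Write $e^{-2t}=2\cosh^2t-1-\sinh2t$ and integrate by parts, using $\Psi(0)=-\lambda$. We obtain
\begin{gather*}
\int_0^\infty\Psi'\,dt=\lambda,\qquad\int_0^\infty\Psi'\cdot(t+\tfrac12\sinh2t)\,dt=-2s(s-1)I_s,\\
\int_0^\infty\Psi'e^{-2t}\,dt=s^2(2I_{s+1}-1).
\end{gather*}
Substitute these into (\ref{eq:ray}) and divide by $sA$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
Let $x=(\sigma_+^2+\sigma_-^2)/8$. If $x=0$, then all the $b_k$ with $k\ge1$ vanish by Lemma \ref{varformula}, so $\Gamma$ is Fuchsian and $\delta=1$.

Suppose that $x>0$ and, for the sake of contradiction, that $\delta\le s:=1+x$. Averaging Lemma \ref{coeff} over the two sides gives
\begin{equation}\label{eq:x}
0\le q\le\frac m3,\qquad2x\le\frac{2m}3+q\le m<1.
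\end{equation}
Since $m\ge2x$ and $2^n\ge n+1$, Lemma \ref{grunsky} implies
$$\frac{V_R}A\ge\frac{3m}4\sum_{n\ge0}\frac{m^n}{n+1}\ge\frac{3m}{4(1-x)}=\frac{3m}{4(2-s)}.$$
Let $c=s(2I_{s+1}-1)$. By Lemma \ref{rayleigh} and (\ref{eq:x}),
\begin{equation}\label{eq:contra}
I_s\Bigl(\frac{2m}3+q\Bigr)\ \ge\ \frac{3m}4+\frac{9c}4\,q.
\end{equation}
Both sides are affine in $q$. So it suffices to show that (\ref{eq:contra}) fails at $q=0$ and at $q=m/3$.

At $q=0$ it fails because $I_s\le1$. At $q=m/3$ it reads $I_s\ge\frac34(1+c)$. However, $4s^2/(2s+1)\ge\frac43+\frac{16}9x$ by convexity, and $I_s\ge2/3$. Hence
$$\frac34(1+c)=\frac34\Bigl(\frac{4s^2}{2s+1}I_s-x\Bigr)\ge I_s+x\Bigl(\frac43I_s-\frac34\Bigr)>I_s.$$
This contradiction shows that $\delta>1+x$.

It remains to check sharpness. Fix $X_+$ and consider a path $\Gamma_\epsilon$ in the Bers slice through the Fuchsian point. Represent its tangent vector by a harmonic Beltrami coefficient $\nu$, and let $a=\fint|\nu|^2>0$. McMullen's theorem \cite{Mc} and the Ahlfors--Weill formula state that
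$$\delta-1=\tfrac16a\epsilon^2+o(\epsilon^2),\qquad9q_+=a\epsilon^2+o(\epsilon^2).$$
Regard $q_+$ as a smooth function $Q(X,Y)$ on the square of Teichm\"uller space. Taking mirror images shows that $q_-=Q(Y,X)$. Since $Q$ is non-negative and vanishes on the diagonal, its Hessian there is a quadratic form in $\dot X-\dot Y$. Thus $q_-=q_++o(\epsilon^2)$. By Lemma \ref{coeff},
\begin{equation}\label{eq:sharp}
\delta-1\ \ge\ x\ \ge\ \tfrac34(q_++q_-)\ =\ \tfrac16a\epsilon^2+o(\epsilon^2).
\end{equation}
So $(\delta-1)/x\to1$. \qed

\begin{proof}[Proof of Corollary \ref{cor}]
The two inequalities in (\ref{eq:sharp}) hold for every group. Together with (\ref{eq:wp}), they give the first statement, and the last equality in (\ref{eq:sharp}) shows that it is sharp. The second statement follows from Theorem \ref{main} and (\ref{eq:principle}).
\end{proof}

\section{A counterexample for repellers}

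We now prove Theorem \ref{repeller}. We first find a Bloch polynomial whose maximum is comparable to its standard deviation, using a recursion of Rudin--Shapiro type as in Fournier \cite{Fo}. We then iterate it in the manner of a conformal snowflake \cite{BS}.

\subsection{The building block}
Fix a large integer $n$, and set $d=4^{n+1}$ and $R=2^{1/d}$. Let $P_0=0$, $Q_0=1$, and for $1\le j\le n$,
$$P_j=P_{j-1}+n^{-1/2}z^{4^j}Q_{j-1},\qquad Q_j=Q_{j-1}-n^{-1/2}z^{-4^j}P_{j-1}.$$
On the unit circle, $|P_j|^2+|Q_j|^2=(1+1/n)^j<4$. By induction, $P_j$ has frequencies in $[1,4^j]$, while $Q_j$ has frequencies in $(-4^j,0]$ and constant term $1$. Consider
$$b=\sqrt n\,P_n=\sum_{j=1}^nz^{4^j}Q_{j-1}.$$
The $j$-th summand has frequencies in $(\frac34\cdot4^j,4^j]$ and is bounded by $4$ for $|z|\le R$. Using Bernstein's inequality and the Schwarz lemma, we find that for $|z|<R$,
\begin{equation}\label{eq:b}
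|b|\le4\sqrt n,\qquad|b'|\le C\min\Bigl(d,\frac1{R-|z|}\Bigr),\qquad\int_{|z|<R}|b'|^2\le Cd.
\end{equation}
Moreover, $\deg b<d$ and $\sum_k|\hat b(k)|^2\ge n$.

Let $\psi(z)=\int_0^ze^{\epsilon b}$, where $\epsilon>0$ is a small absolute constant. By (\ref{eq:b}) and Becker's criterion, $\psi$ is univalent on $\{|z|<R\}$. Integrating (\ref{eq:b}) also gives $|\log(\psi(z)/z)|\le1/10$ there. Hence
$$F=(\psi^{-1})^d:\ \psi(\{|z|<R\})\to\{|z|<2\}$$
is a polynomial-like map of degree $d$. Its only critical point is the fixed point $0$. So $F$ is hyperbolic, and its Julia set $\mathcal J$ is a quasicircle. The Riemann map $\Phi(z)=z+\cdots$ onto the interior of $\mathcal J$ satisfies $F(\Phi(z))=\Phi(z^d)$.

\subsection{Dimension and variance}
Write $\Phi(z)=ze^{h(z)}$ with $h(0)=0$, and let $w=\psi^{-1}\circ\Phi$. Then $w^d=\Phi(z^d)$, so
$$w=ze^{h(z^d)/d},\qquad h(z)=\log\frac{\psi(w)}w+\frac{h(z^d)}d.$$
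Iterating the second identity gives $|h|\le1/5$. In particular, $|w-z|\le C/d$, and $|F|\asymp1$ on $\mathcal J$. By (\ref{eq:b}), $\log|F'|\ge\log d-C\sqrt n$ on $\mathcal J$. Bowen's formula now shows that
$$\Hdim\mathcal J\le\frac{\log d}{\log d-C\sqrt n}=1+O(n^{-1/2}).$$

Let $B=\log\Phi'$. Differentiating $\Phi=\psi(w)$ and $w^d=\Phi(z^d)$, we get
$$B(z)-B(z^d)=\epsilon b(z)+E(z),\qquad E(z)=\epsilon\bigl(b(w)-b(z)\bigr)-\Bigl(1-\frac1d\Bigr)h(z^d).$$
By (\ref{eq:b}), $|E|\le C$. The Dirichlet integral of $h$ is bounded, since $|h|\le1/5$ and $\Phi(\D)$ has bounded area. As $w$ is univalent, (\ref{eq:b}) shows that the Dirichlet integral of $E$ is at most $Cd$. Thus
$$\sum_k|\hat E(k)|^2\le C,\qquad\sum_k|\hat E(kd^i)|^2\le Cd^{1-i}\quad(i\ge1).$$
For $1\le k<d$ and $j\ge0$, we have $\hat B(kd^j)=\epsilon\hat b(k)+\sum_{i=0}^j\hat E(kd^i)$. By the triangle inequality, for large $n$ and every $j$,
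$$\sum_{d^j\le k<d^{j+1}}|\hat B(k)|^2\ge(\epsilon\sqrt n-C)^2.$$
By Parseval's identity, $\sigma^2(\log\Phi')\ge(\epsilon\sqrt n-C)^2/\log d$. The right side tends to $\epsilon^2/\log4$ as $n\to\infty$. This proves Theorem \ref{repeller}. \qed

\begin{thebibliography}{99}

\bibitem{AIPP} K. Astala, O. Ivrii, A. Per\"al\"a, I. Prause, \emph{Asymptotic variance of the Beurling transform}, Geom. Funct. Anal. 25 (2015).

\bibitem{At} M. F. Atiyah, \emph{Elliptic operators, discrete groups and von Neumann algebras}, Ast\'erisque 32--33 (1976).

\bibitem{BS} D. Beliaev, S. Smirnov, \emph{Random conformal snowflakes}, Ann. of Math. 172 (2010).

\bibitem{BeSc} S. Bergman, M. Schiffer, \emph{Kernel functions and conformal mapping}, Compositio Math. 8 (1951).

\bibitem{BIPS} I. Binder, O. Ivrii, I. Prause, S. Smirnov, \emph{Brennan's conjecture and the universal integral means spectrum}, arXiv:2610.23853.

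\bibitem{Bo} R. Bowen, \emph{Hausdorff dimension of quasi-circles}, Publ. Math. IH\'ES 50 (1979).

\bibitem{BBB} M. Bridgeman, J. Brock, K. Bromberg, \emph{Schwarzian derivatives, projective structures, and the Weil--Petersson gradient flow for renormalized volume}, Duke Math. J. 168 (2019).

\bibitem{BT} M. Bridgeman, E. Taylor, \emph{An extension of the Weil--Petersson metric to quasi-Fuchsian space}, Math. Ann. 341 (2008).

\bibitem{Ca} R. Canary, \emph{On the Laplacian and the geometry of hyperbolic 3-manifolds}, J. Differential Geom. 36 (1992).

\bibitem{Ep} C. Epstein, \emph{Envelopes of horospheres and Weingarten surfaces in hyperbolic 3-space}, preprint (1984).

\bibitem{EM} A. Eskin, C. McMullen, \emph{Mixing, counting, and equidistribution in Lie groups}, Duke Math. J. 71 (1993).

\bibitem{Fo} J. Fournier, \emph{An interpolation problem for coefficients of $H^\infty$ functions}, Proc. Amer. Math. Soc. 42 (1974).

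\bibitem{He} H. Hedenmalm, \emph{Geometric folding and maximal asymptotic variance}, arXiv:2611.09697.

\bibitem{Iv} O. Ivrii, \emph{On Makarov's principle in conformal mapping}, arXiv:1604.05619.

\bibitem{KS} K. Krasnov, J.-M. Schlenker, \emph{On the renormalized volume of hyperbolic 3-manifolds}, Comm. Math. Phys. 279 (2008).

\bibitem{Mak} N. G. Makarov, \emph{On the distortion of boundary sets under conformal mappings}, Proc. London Math. Soc. 51 (1985).

\bibitem{Mc} C. McMullen, \emph{Thermodynamics, dimension and the Weil--Petersson metric}, Invent. Math. 173 (2008).

\bibitem{OAI} OpenAI, \emph{Brennan's conjecture and sharp inverse-square integral means}, preprint (2026).

\bibitem{Po} Ch. Pommerenke, \emph{Univalent Functions}, Vandenhoeck \& Ruprecht, 1975.

\bibitem{Sa} A. Sanders, \emph{Entropy, minimal surfaces and negatively curved manifolds}, Ergodic Theory Dynam. Systems 38 (2018).

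\bibitem{Su} D. Sullivan, \emph{Related aspects of positivity in Riemannian geometry}, J. Differential Geom. 25 (1987).

\bibitem{TT1} L. Takhtajan, L.-P. Teo, \emph{Liouville action and Weil--Petersson metric on deformation spaces, global Kleinian reciprocity and holography}, Comm. Math. Phys. 239 (2003).

\bibitem{TT2} L. Takhtajan, L.-P. Teo, \emph{Weil--Petersson metric on the universal Teichm\"uller space}, Mem. Amer. Math. Soc. 183 (2006).

\end{thebibliography}
\end{document}
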